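\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conds}{Condition}
\newtheorem*{question*}{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\db}{\bar\partial_b}
\newcommand{\one}{\mathbf{1}}

\title{Fast Convergence for Langevin Diffusion\\ up to the Fano Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider sampling from a density proportional to $e^{-\beta f}$ when the minimizers of $f$ form a manifold that is given only implicitly. Moitra and Risteski proved fast mixing for several such problems, at very low temperature and from a start near the manifold, and proposed curvature as the quantity that controls the complexity. We confirm this proposal in a sharp, worst-case form for complex polynomial equations.

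Let $F_1,\dots,F_n$ be arbitrary homogeneous polynomials of degree $p$ on the unit sphere of $\C^N$, and let $f=\sum_i|F_i|^2$. If $pn\le N-20pN^{2/3}$, then Langevin diffusion has Poincar\'e constant at most $600\,(1-pn/N)^{-2}$. This holds at every temperature and for every system, however singular, and gives polynomial mixing from every start. A polynomial-time sampler exists whenever $pn<N$. For fixed $p\ge2$ and $\gamma>0$, sampling becomes NP-hard once $pn$ may reach $N+N^{\gamma}$, although $f$ still has no spurious local minima. The dividing line $pn=N$ is where the first Chern class of the solution set changes sign. The main new tool writes the Gibbs measure as a mixture of zero-temperature measures of randomly perturbed systems.

We also give polynomial-time sampling and integration for every Lipschitz, phase-invariant plurisubharmonic potential, and volume estimation for the corresponding nonconvex bodies.
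\end{abstract}

\section{Introduction}

Sampling from a density proportional to $e^{-\beta f}$ is tractable when $f$ is convex and intractable in general. A common reason for convexity to fail is that $f$ has a whole curved set of minimizers. Two situations of this kind motivate us.
\begin{enumerate}
\item \textbf{Overparameterized models.} If $N$ parameters are fitted to $n<N$ observations, the exact fits form a set of dimension at least $N-n$. Noisy gradient methods move along this set, and one would like to know how quickly they explore it.
\item \textbf{Energy-based models.} An energy built from nonlinear features concentrates the model near the common zeros of the features. The model is useful only if it can be sampled.
\end{enumerate}

Moitra and Risteski \cite{MR} gave a recipe for analyzing Langevin diffusion near a manifold of minima, and applied it to low-rank matrix problems. In their applications the manifold is a group orbit, $\beta$ is a large polynomial in the dimension, and the chain starts close to the orbit. They end by calling for a better understanding of the algorithmic role of curvature. We take up the following form of that problem.

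\begin{question*}
Is there a rich family of objectives for which the curvature of the set of minimizers alone decides whether sampling is tractable, for all instances and at all temperatures?
\end{question*}

We show that complex polynomial least squares is such a family. Let $S$ be the unit sphere of $\C^N$, with uniform probability measure $\sigma$. Let $F=(F_1,\dots,F_n)$ be \emph{forms}, that is, homogeneous polynomials, of degree $p\ge1$. Put
\[
f=\sum_{i=1}^n|F_i|^2,\qquad \mu_\beta\propto e^{-\beta f}\sigma,\qquad \nu=N-pn .
\]
Langevin diffusion is the process on $S$ with generator $\Delta-\beta\nabla f\cdot\nabla$. Its stationary law is $\mu_\beta$.

The number $\nu$ measures curvature. If the variety $\{F=0\}\subset\mathbb{CP}^{N-1}$ is a smooth complete intersection, its Ricci form is cohomologous to $\nu$ times the Fubini--Study form, in the standard normalization. Such a variety is called \emph{Fano} when $\nu>0$. The sign of $\nu$ gives no pointwise bound on the induced metric. The variety can have arbitrarily thin necks, and we also allow it to be singular or reducible.

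\section{Overview of Results}

Our first contribution is that $\nu>0$ is the right condition for sampling, up to lower-order terms.

\medskip\noindent\textbf{Theorem (Informal).} \emph{Fix $p\ge2$ and $\varepsilon>0$, and let $N$ be large. If $pn\le(1-\varepsilon)N$, then Langevin diffusion has spectral gap $\Omega(\varepsilon^2)$ for every $F$ and every $\beta$. If $pn<N$, then $\mu_\beta$ can be sampled in polynomial time. If $pn\le(1+\varepsilon)N$ is all that is known, sampling is NP-hard.}
\medskip

Theorems~\ref{t:main} and~\ref{t:hard} are the formal statements. The transition is invisible in the optimization landscape: every local minimum of $f$ on $S$ is a zero of $F$ as long as $n\le N-2$ (see Section~\ref{s:levi}).

As an example, take $z=(X,t)$ with $X\in\C^{d\times k}$ and $t\in\C$, and let $F_i=\operatorname{Tr}(A_i^TXX^T)-b_it^2$. This is the matrix objective of \cite{MR}, with complex entries and a learnable scale. It mixes for \emph{all} measurements $A_i$, data $b_i$ and temperatures once there are slightly more than twice as many parameters as measurements. No isometry or incoherence assumption is used. We make no claim about the real posterior in \cite{MR}. The complex field is essential, since over $\R$ the worst-case problem is already NP-hard with $N^\gamma$ quadratic equations (Section~\ref{s:hard}).

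Our second contribution is an algorithm for a general class of nonconvex potentials.

\medskip\noindent\textbf{Theorem (Informal).} \emph{Suppose a Lipschitz function $f$ on $\C^N$ satisfies $f(e^{i\theta}z)=f(z)$ and $\nabla^2f(w,w)+\nabla^2f(iw,iw)\ge0$ for all $w$. Then $e^{-f}$ can be sampled and integrated over a ball in polynomial time, using only values of $f$.}
\medskip

So convexity is needed only on average over the symmetry. Theorem~\ref{t:oracle} is the formal statement. It also covers real objectives with orthogonal symmetry. For $X\in\R^{d\times k}$ with $k$ even, pair the columns into complex vectors. Then $\sum_i\ell_i(\operatorname{Tr}(X^TA_iX))$ qualifies whenever $A_i\succeq0$ and each $s\mapsto\ell_i(e^s)$ is convex and nondecreasing.

\section{Prior work}

\textbf{Complex geometry:} Our basic tool is H\"ormander's $L^2$ estimate \cite{Hor,Dem}. Futaki \cite{Fut} proved the corresponding eigenvalue bound on Fano manifolds. It covers phase-invariant functions at $\beta=\infty$ when the variety is smooth. It does not apply at finite $\beta$, because the complex Hessian of $\beta f$ on projective space has eigenvalues as negative as $-p\beta f$.

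In flat space, Cordero-Erausquin \cite{CE} and Cordero-Erausquin and Klartag \cite{CEK} used circle symmetry to turn H\"ormander's estimate into a variance bound for invariant functions. Chafa\"i \cite{Cha} recently obtained the optimal Poincar\'e inequality for real symmetric observables of the Ginibre gas, allowing rotationally invariant plurisubharmonic perturbations; see also \cite{Ros,BL}. Proposition~\ref{p:flat} below is the flat case of that argument, and we do not claim it as new. Our decomposition uses the incidence variety of pairs (system, solution), as in the work of Shub and Smale \cite{SS}.

\textbf{Langevin diffusion:} After \cite{MR}, Poincar\'e and log-Sobolev inequalities were proved under local Polyak--\L ojasiewicz conditions \cite{GHS} and under strict saddle conditions on manifolds \cite{LE,Cap}. These results need low temperature, and their constants depend on the conditioning of the instance. Results for spherical spin glasses and spiked matrices \cite{HMRW,GGY} concern random instances, as does the work of Montanari and Subag \cite{MS} on solving polynomial systems. Combining a local Poincar\'e inequality with an escape estimate is a standard plan \cite{BBCG}. What is new here is how both are obtained uniformly in $F$.

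\textbf{Beyond log-concavity:} The case $p=1$ is a Bingham distribution, which can be sampled efficiently \cite{GLLR}. Volume estimation for convex bodies goes back to \cite{DFK}. It extends to star-shaped bodies whose kernel holds an inverse polynomial fraction of the volume \cite{CDV}. Our bodies need not have that property. Vempala and Wibisono \cite{VW} sample nonconvex bodies for which isoperimetry and a volume growth bound are assumed. Our threshold is similar in spirit to the one for the hard-core model \cite{Sly}.

\section{Formal results and technical overview}

Write $C_P(\mu)$ for the least $C$ such that $\Var_\mu(u)\le C\,\E_\mu|\nabla u|^2$ for all real $u$. Write $B_r$ for the open ball of radius $r$ in $\C^N$, and $\|f\|_\infty=\max_Sf$. Algorithms are described in the real-arithmetic model.

\subsection{Polynomial systems}

\begin{thm}[Main, polynomial systems]\label{t:main}
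Let $F_1,\dots,F_n$ be any forms of degree $p$, and let $\beta\ge0$.
\begin{enumerate}
\item[(1)] \textbf{Continuous process:} If $\nu\ge20pN^{2/3}$, then
\[
C_P(\mu_\beta)\le 600\,(N/\nu)^2 .
\]
From any starting point, the law $\rho_t$ of Langevin diffusion at time $t\ge1$ satisfies
\[
d_{TV}(\rho_t,\mu_\beta)\le\exp\Big(3Np^2\beta\|f\|_\infty-\frac{\nu^2(t-1)}{600N^2}\Big).
\]
\item[(2)] \textbf{Discrete algorithm:} Fix $p$. If $\nu\ge1$, then $\mu_\beta$ can be sampled to total variation error $\epsilon$ in time $\poly(N,\beta\|f\|_\infty,\log(1/\epsilon))$, given an upper bound on $\|f\|_\infty$ that is used in its place.
\end{enumerate}
\end{thm}

\begin{thm}[Hardness beyond the threshold]\label{t:hard}
Fix $p\ge2$ and $\gamma\in(0,1)$. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm samples $\mu_\beta$ to total variation error $1/2$ for all systems with
\[
pn\le N+N^\gamma,\qquad \|f\|_\infty\le2N^{p+2},\qquad\beta=N^{p+3}.
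\]
\end{thm}

\subsection{General potentials}

A function or set is \emph{invariant} if it is unchanged by $z\mapsto e^{i\theta}z$. A continuous function is \emph{plurisubharmonic} (psh) if it is subharmonic on every complex line.

\begin{thm}[Main, general potentials]\label{t:oracle}
Let $f$ be invariant, psh and $L$-Lipschitz on $B_2$, and be given by a value oracle.
\begin{enumerate}
\item[(1)] The density proportional to $e^{-f}\one_{B_1}$ can be sampled to total variation error $\epsilon$ in time $\poly(N,L,\log(1/\epsilon))$.
\item[(2)] With probability $3/4$, the integral $\int_{B_1}e^{-f}$ can be estimated within a factor $1\pm\epsilon$ in time $\poly(N,L,1/\epsilon)$.
\end{enumerate}
Let $K\subseteq B_1$ be an invariant pseudoconvex domain that is star-shaped about every point of $B_r$, given by a membership oracle. Then uniform sampling from $K$ and estimation of $\vol K$ have the same complexity, with $1/r$ in place of $L$.
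\end{thm}

\subsection{The recipe}\label{s:recipe}

Replacing $F$ by $\sqrt\beta F$, we may take $\beta=1$ and write $\mu=\mu_1$. For a smooth real invariant $u$ on $S$, put
\[
\|u\|^2=\E_\mu u^2,\qquad \En(u)=\tfrac14\E_\mu|\nabla u|^2,\qquad \ell=n+\frac{\nu}{2p}.
\]
Part (1) of Theorem~\ref{t:main} follows from two inequalities, which we prove for all such $u$.

\begin{conds}[Nearness to the variety]\label{c:near}
$\displaystyle \E_\mu[u^2\one_{f\le\ell}]\ge\frac{\nu}{4N}\|u\|^2-\frac{260N}{\nu}\En(u)$.
\end{conds}

\begin{conds}[Poincar\'e inequality near the variety]\label{c:local}
For some constant $c=c(u)$,
\[
\E_\mu[(u-c)^2\one_{f\le\ell}]\le\frac8\nu\En(u)+\frac{\nu}{8N}\|u-c\|^2 .
\]
\end{conds}

\textbf{Establishing Condition~\ref{c:local}:} Projective space supplies curvature $N$, and the potential removes at most $pf$ of it. So the total is positive on $\{f<N/p\}$. Cutting $u$ off to this region costs a term $|\nabla f|^2$, which can be huge. It is harmless when measured in the metric given by the complex Hessian.

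\textbf{Establishing Condition~\ref{c:near}:} This is the main step. We must exclude traps at high energy, where the curvature is negative and no local argument is available. We write $\mu$ as a mixture of measures carried by the perturbed varieties $\{F=G\}$, with $G$ a Gaussian system. Each of these has curvature about $\nu$, at every energy. Any inequality that is \emph{linear in the measure} passes from them to $\mu$. The Poincar\'e inequality is not linear in the measure, but H\"ormander's estimate for sections of a negative line bundle is. We use it twice for each equation: first to show that $|F_i|^2$ is rarely large, and then to show that its mean is at most about $1$. Both statements hold under the tilted measure $u^2\mu$, up to an error controlled by $\En(u)$.

\section{Crash course in complex geometry and diffusion processes}

\subsection{Levi forms}\label{s:levi}

We write $\langle a,w\rangle=\sum_j a_j\bar w_j$. The \emph{Levi form} of a smooth function $\varphi$ at $z$ is
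\[
\Lv\varphi(w)=\partial_t\partial_{\bar t}\,\varphi(z+tw)\big|_{t=0}=\tfrac14\big(\nabla^2\varphi(w,w)+\nabla^2\varphi(iw,iw)\big).
\]
It is nonnegative everywhere exactly when $\varphi$ is psh. Sums and maxima of psh functions are psh. An invariant psh function is nondecreasing along rays from the origin, by the maximum principle.

An invariant function on $S$ is extended to be constant along rays. Its Levi form at $z\in S$ is evaluated only on $z^\perp=\{w:\langle w,z\rangle=0\}$.

\begin{lem}[Levi form of a loss]\label{l:levi}
Let $P$ be a vector of forms of degree $p$. Let $h$ be smooth on $[0,\infty)$, with $xh'(x)$ nondecreasing and at most $b$. Then, on $S$,
\[
\Lv[h(|P|^2)](w)\ge-pb|w|^2 .
\]
If $h(x)=x$ on $[0,a]$, the term $|P'(z)w|^2$ may be added on the right wherever $|P(z)|^2\le a$.
\end{lem}

\begin{proof}
For $w\perp z$, the extension of $x=|P|^2$ at $z+tw$ is $|P(z+tw)|^2(1+|t|^2|w|^2)^{-p}$. Hence
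\[
\Lv[h(|P|^2)](w)=h'(x)|P'w|^2+h''(x)|\langle P'w,P\rangle|^2-pxh'(x)|w|^2 .
\]
We have $h'\ge0$, $h'+xh''\ge0$ and $|\langle P'w,P\rangle|^2\le x|P'w|^2$. So the first two terms have a nonnegative sum. If $x\le a$, that sum is $|P'w|^2$.
\end{proof}

For $0<a<b$, we fix a function $h_{a,b}$ satisfying all hypotheses of the lemma. To construct one, integrate $g(x)/x$, where $g\le b$ is smooth, nondecreasing, and equal to $x$ on $[0,a]$.

The computation also gives $\Lv f(w)=-pf|w|^2$ for $w\in z^\perp\cap\ker F'$. If $n\le N-2$, this space is nonzero, so a point with $f>0$ is never a local minimum.

\subsection{H\"ormander's estimate}

Let $\bar\partial v=(\partial v/\partial\bar z_j)_j$. For a function $v$ on $S$, let $\db v$ be the projection to $z^\perp$ of $\bar\partial$ of any extension of $v$. For real invariant $u$ we have $|\db u|^2=|\nabla u|^2/4$. For a form $P$, put $D_P=\db\bar P$. Then $\langle D_P,w\rangle=\overline{P'w}$ for $w\perp z$, and for any Lipschitz $\psi$,
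\begin{equation}\label{e:chain}
\db\big(\bar P\,\psi(|P|^2)\big)=\big(\psi(x)+x\psi'(x)\big)D_P,\qquad x=|P|^2 .
\end{equation}
For a positive Hermitian form $A$, the dual norm is $|a|_A=\sup_w|\langle a,w\rangle|/A(w)^{1/2}$.

\begin{thm}[{\cite{Hor}; \cite[Ch.~VIII]{Dem}}]\label{t:hor}\
\begin{enumerate}
\item[(a)] Let $\Omega$ be $\C^N$ or a ball. Let $V=\varphi+\psi$, where $\varphi$ is continuous and psh, and $\psi$ is smooth with Levi form $A>0$. For locally Lipschitz $v\in L^2(\Omega,e^{-V})$, the squared distance from $v$ to the holomorphic functions in this space is at most $\int_\Omega|\bar\partial v|_A^2e^{-V}$.
\item[(b)] Let $\varphi$ be smooth and invariant on $S$, and let $q\ge0$ be an integer. Suppose $A(w)=(N-q)|w|^2+\Lv\varphi(w)$ is positive on $z^\perp$ for all $z\in S$. Let $v$ be Lipschitz with $v(e^{i\theta}z)=e^{-iq\theta}v(z)$. If $q=0$, assume also that $\int ve^{-\varphi}d\sigma=0$. Then
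\[
\int|v|^2e^{-\varphi}d\sigma\le\int|\db v|_A^2\,e^{-\varphi}d\sigma .
\]
\end{enumerate}
\end{thm}

Part (b) is the $L^2$ estimate on $\mathbb{CP}^{N-1}$ for $\mathcal O(-q)=K_{\mathbb{CP}^{N-1}}\otimes\mathcal O(N-q)$. The form $A$ is the curvature of the second factor with weight $e^{-\varphi}$. The holomorphic sections of $\mathcal O(-q)$ are the constants if $q=0$, and only zero if $q>0$. As a check on the normalization, equality holds for $\varphi=0$, $q=1$ and $v=\bar z_1$.

\subsection{Diffusions}

We use three standard facts. Along Langevin diffusion, $\chi^2(\rho_t,\mu)$ decays at least as fast as $e^{-2t/C_P(\mu)}$. Always $d_{TV}\le\frac12\sqrt{\chi^2}$. Finally, changing the potential by a function of oscillation $s$ changes $C_P$ by a factor of at most $e^s$ (Holley--Stroock).

\section{Decomposition recipe: mixtures of perturbed varieties}

A \emph{Kostlan form} is $G(z)=\sum g_{j_1\dots j_p}z_{j_1}\cdots z_{j_p}$, where the $N^p$ coefficients are independent standard complex Gaussians. Thus $\E\,G(z)\overline{G(z')}=\langle z,z'\rangle^p$, and the law of $G$ is unitarily invariant.

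At each $z\in S$, the value $G(z)$ has density $\pi^{-1}e^{-|c|^2}$. So the Gibbs weight $e^{-|F_i(z)|^2}$ is proportional to the density of the event $G(z)=F_i(z)$. To keep all weights smooth, we replace the delta function by a kernel with nearly the least possible decay. Put $s=1+1/(pn)$ and
\[
k_\eta(c)=(s-1)\,\eta^{2(s-1)}(\eta^2+|c|^2)^{-s},\qquad c\in\C,\ \eta>0 .
\]
Let $G_1,\dots,G_n$ be independent Kostlan forms. For $I\subseteq[n]$, define the invariant weight
\[
W_I=\prod_{j\in I}k_\eta(F_j-G_j).
\]
From now on we write $f_j=|F_j|^2$.

\begin{lem}[Decomposing the distribution]\label{l:dec}\
\begin{enumerate}
\item[(1)] For all $G$ and $\eta$, we have $\Lv[-\log W_I](w)\ge-(p|I|+1)|w|^2$.
\item[(2)] For $z\in S$, as $\eta\to0$, we have $\E_GW_I(z)\to e^{-\sum_{j\in I}f_j(z)}$. More generally, for $i\in I$ and bounded continuous $a$,
\[
\E_G\big[W_I(z)\,a(G_i(z))\big]\to a(F_i(z))\,e^{-\sum_{j\in I}f_j(z)} .
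\]
These expectations are bounded uniformly in $z$ and $\eta$.
\item[(3)] The vector $D_{G_i}(z)$ is centered and independent of $(G_j(z))_j$, with $\E|D_{G_i}(z)|^2=p(N-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Lemma~\ref{l:levi} to each factor, with $h(x)=s\log(\eta^2+x)$ and $b=s$. Then use $sp|I|\le p|I|+1$.

For (2), the functions $k_\eta/\pi$ are probability densities on $\C$ that form an approximate identity. The expectation factors over $j$, and the $i$th factor is
$\pi^{-1}\int k_\eta(F_i(z)-c)\,a(c)\,e^{-|c|^2}dc$.

For (3), take $z=e_1$ by unitary invariance. Then $G_i(z)=g_{1\dots1}$. Each of the $N-1$ coordinates of $D_{G_i}(z)$ is the conjugate of a sum of $p$ other coefficients.
\end{proof}

\section{Warmup: flat space}

The simplest use of symmetry is to remove the holomorphic obstruction in Theorem~\ref{t:hor}(a). We follow \cite{CEK,Cha}.

\begin{prop}\label{p:flat}
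Let $\Omega$ be $\C^N$ or $B_r$, and let $\alpha>0$. Suppose $V-\frac\alpha2|z|^2$ is continuous, invariant and psh. Then $\rho\propto e^{-V}\one_\Omega$ satisfies $C_P(\rho)\le1/\alpha$.
\end{prop}

\begin{proof}
Averaging over circles shows that every integrable holomorphic function $H$ satisfies
\begin{equation}\label{e:mean}
\E_\rho H=H(0).
\end{equation}
Let $u$ be real with mean zero, and let $H$ be its projection onto the holomorphic functions in $L^2(\rho)$. Then $H(0)=\E_\rho H=0$, so $\E_\rho H^2=0$. That is, $H$ and $\bar H$ are orthogonal.

Since $u$ is real, its inner product with each of $H$ and $\bar H$ is $\E_\rho|H|^2$. Bessel's inequality gives $2\E_\rho|H|^2\le\E_\rho u^2$. Therefore
\[
\E_\rho u^2\le2\,\E_\rho|u-H|^2\le2\cdot\frac2\alpha\,\E_\rho|\bar\partial u|^2=\frac1\alpha\E_\rho|\nabla u|^2. \qedhere
\]
\end{proof}

\section{Polynomial objectives: proof of Theorem~\ref{t:main}(1)}

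We keep the notation of Section~\ref{s:recipe}. We assume $\nu\ge20pN^{2/3}$, and we put
\[
T=\frac{\nu}{8p}.
\]
Since $\nu\le N$, the assumption forces $\nu\ge8000p^3$. Throughout, $u$ is smooth, real and invariant, unless we say otherwise.

\subsection{No single equation is badly violated}

\begin{lem}\label{l:tail}
$\displaystyle R:=\sum_{i=1}^n\E_\mu[u^2\one_{f_i>T}]\le\frac{\nu}{16N}\|u\|^2+\frac{128N}{\nu}\En(u)$.
\end{lem}

\begin{proof}
Fix $i$, and define
\[
\psi(x)=x^2(T+x)^{-5/2},\qquad \omega(x)=x\psi(x)^2=\Big(\frac{x}{T+x}\Big)^5 .
\]
Then $\omega\le1$, the function $\psi$ is bounded, and $0\le\psi+x\psi'\le3\psi$.

Apply Theorem~\ref{t:hor}(b) with $q=p$, weight $W_{[n]}$, and
\[
v=u\,\bar G_i\,\psi(|G_i|^2).
\]
By Lemma~\ref{l:dec}(1), $A\ge N-p-pn-1\ge\nu/2$. Writing $x=|G_i|^2$ and using \eqref{e:chain},
\[
\frac\nu2\int u^2\omega(x)\,W_{[n]}\,d\sigma\le\int\Big|\bar G_i\psi(x)\,\db u+u\,\big(\psi(x)+x\psi'(x)\big)D_{G_i}\Big|^2W_{[n]}\,d\sigma .
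\]
Take the expectation over $G$. By Lemma~\ref{l:dec}(3), the cross term vanishes and $|D_{G_i}|^2$ may be replaced by $p(N-1)$. Now let $\eta\to0$, using Lemma~\ref{l:dec}(2) and dominated convergence. We obtain
\[
\frac\nu2\,\E_\mu[u^2\omega(f_i)]\le\En(u)+9pN\,\E_\mu\big[u^2\omega(f_i)/f_i\big].
\]
With $\tau=18pN/\nu$, this reads
\begin{equation}\label{e:drift}
\E_\mu\big[u^2\omega(f_i)(1-\tau/f_i)\big]\le\frac2\nu\En(u).
\end{equation}

Our assumption gives $\tau/T=144p^2N/\nu^2\le0.36\,N^{-1/3}$. We claim that
\[
\omega(x)(1-\tau/x)\ge\tfrac1{64}\one_{x>T}-(\tau/T)^5 .
\]
For $x>T$, the two factors on the left are at least $1/32$ and $1/2$. For $\tau\le x\le T$, the left side is nonnegative. For $x<\tau$, it is at least $-\tau x^4/T^5$. This proves the claim.

Insert the claim in \eqref{e:drift} and sum over $i$:
\[
R\le64n(\tau/T)^5\|u\|^2+\frac{128n}{\nu}\En(u).
\]
Finally, $64n(\tau/T)^5\le N^{-2/3}\le\nu/(16N)$.
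\end{proof}

\subsection{Each equation has mean energy about one}

\begin{lem}\label{l:equi}
For every $i$, with $\delta=\nu/(8N)$,
\[
\E_\mu[u^2f_i\one_{f_i\le T}]\le(1+\delta)\|u\|^2+6\,\E_\mu[u^2\one_{f_i>T}]+\frac{4N}{\nu}\En(u).
\]
\end{lem}

\begin{proof}
This time we perturb only the other equations. Let $I=[n]\setminus\{i\}$, and use the weight $e^{-h(f_i)}W_I$ with $h=h_{2T,3T}$. Take $q=p$. By Lemmas~\ref{l:levi} and~\ref{l:dec}(1),
\[
A\ge N-p-\big(p(n-1)+1\big)-3pT=\tfrac58\nu-1\ge\nu/2 .
\]
On $\{f_i\le2T\}$ we have the stronger bound $A(w)\ge\frac\nu2|w|^2+|F_i'w|^2$. So $|D_{F_i}|_A\le1$ there.

Let $\chi$ equal $1$ on $[0,T]$, vanish on $[2T,\infty)$, and be linear in between. Then
\[
x\chi(x)^2\le T,\qquad\big(\chi(x)+x\chi'(x)\big)^2\le1+3\cdot\one_{x>T}.
\]
Take $v=u\bar F_i\chi(f_i)$. By \eqref{e:chain} and $(a+b)^2\le(1+\delta)a^2+(1+\delta^{-1})b^2$,
\[
|\db v|_A^2\le\one_{f_i\le2T}\Big[(1+\delta)\,u^2\,(1+3\cdot\one_{f_i>T})+\frac{4T}{\delta\nu}|\db u|^2\Big]
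\]
almost everywhere. Also $|v|^2\ge u^2f_i\one_{f_i\le T}$.

Both bounds are supported where $h(f_i)=f_i$, and neither depends on $G$. Apply Theorem~\ref{t:hor}(b), average over $G$, and let $\eta\to0$. The weight becomes $e^{-f}$ on this support. It remains to note that $3(1+\delta)\le6$ and $4T/(\delta\nu)=4N/(p\nu)$.
\end{proof}

\subsection{Maintaining nearness to the variety}

We now prove Condition~\ref{c:near}. Pointwise,
\[
\one_{f>\ell}\le\frac1\ell\sum_if_i\one_{f_i\le T}+\sum_i\one_{f_i>T}.
\]
Multiply by $u^2$ and apply Lemma~\ref{l:equi}. Since $\ell\ge n$ and $\ell\ge6$,
\[
\E_\mu[u^2\one_{f>\ell}]\le\frac{(1+\delta)n}{\ell}\|u\|^2+2R+\frac{4N}{\nu}\En(u).
\]
We have $\delta n\le\nu/(8p)$, so $(1+\delta)n\le\ell-3\nu/(8p)$. Since $\ell\le N/p$, the first coefficient is at most $1-3\nu/(8N)$. Lemma~\ref{l:tail} then gives
\[
\E_\mu[u^2\one_{f>\ell}]\le\Big(1-\frac{\nu}{4N}\Big)\|u\|^2+\frac{260N}{\nu}\En(u),
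\]
which is Condition~\ref{c:near}.

\subsection{Poincar\'e inequality near the variety}

Use the weight $e^{-h(f)}$ with $h=h_{\ell+T,\,\ell+2T}$, and take $q=0$. By Lemma~\ref{l:levi},
\[
A\ge N-p(\ell+2T)=\nu/4 .
\]
On $\{f\le\ell+T\}$ we also have $A(w)\ge|F'w|^2$. Since $|\langle\db f,w\rangle|=|\langle F,F'w\rangle|\le\sqrt f\,|F'w|$, it follows that $|\db f|_A^2\le f\le N/p$ on that set.

Let $\chi$ equal $1$ on $[0,\ell]$, vanish on $[\ell+T,\infty)$, and be linear in between. Condition~\ref{c:near} with $u=1$ shows that $\E_\mu\chi(f)>0$. So we can choose $c$ such that
\[
v=(u-c)\chi(f)
\]
has mean zero under $\mu$. The function $v$ is supported where $h(f)=f$, so it also has mean zero for the weight $e^{-h(f)}$. Theorem~\ref{t:hor}(b) gives
\[
\E_\mu[(u-c)^2\one_{f\le\ell}]\le\E_\mu v^2\le\frac8\nu\En(u)+\frac{2N}{pT^2}\|u-c\|^2 .
\]
The last coefficient is $128pN/\nu^2$. It is at most $\nu/(8N)$ because $\nu^3\ge1024pN^2$. This proves Condition~\ref{c:local}.

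\subsection{Putting components together}

Apply Condition~\ref{c:near} to $u-c$ and compare with Condition~\ref{c:local}. This gives
\[
\frac{\nu}{8N}\|u-c\|^2\le\frac{268N}{\nu}\En(u),\qquad\text{so}\qquad\Var_\mu(u)\le536\,(N/\nu)^2\,\E_\mu|\nabla u|^2 .
\]
Now let $u$ be any smooth real function, and let $u_0$ be its average over the circle action. Then $\Var_\mu(u)=\Var_\mu(u_0)+\|u-u_0\|^2$, and $\E_\mu|\nabla u_0|^2\le\E_\mu|\nabla u|^2$. The orbits are unit circles, so Wirtinger's inequality gives $\|u-u_0\|^2\le\E_\mu|\nabla u|^2$. Hence $C_P(\mu)\le600(N/\nu)^2$.

It remains to handle a deterministic start. On a great circle, $f$ is a trigonometric polynomial of degree at most $2p$. Bernstein's inequality therefore gives $|\Delta f|\le8Np^2\|f\|_\infty$.

Conjugating the generator by $e^{f/2}$ turns it into $\Delta-\frac14|\nabla f|^2+\frac12\Delta f$. Expanding in spherical harmonics, the heat kernel of $S$ at time $1$, relative to $\sigma$, is at most $\sum_{k\ge0}(2Ne^{1-2N})^k\le4$. By the Feynman--Kac formula,
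\[
\frac{d\rho_1}{d\mu}\le4\exp\big((1+4Np^2)\|f\|_\infty\big).
\]
This also bounds $\chi^2(\rho_1,\mu)$, and the total variation bound follows from the decay of $\chi^2$. \qed

\section{Discretization: proofs of Theorems~\ref{t:oracle} and~\ref{t:main}(2)}

\subsection{Removing the boundary}

Let $f$ be as in Theorem~\ref{t:oracle}. Normalize $f(0)=0$, so that $0\le f(z)\le L|z|$. Put $\lambda=4N+2L$ and
\[
g(z)=\max\{f(z),\lambda(|z|-1)\}+\lambda(|z|-1)_+\quad\text{on }B_2,\qquad g(z)=2\lambda(|z|-1)\quad\text{elsewhere}.
\]
The two formulas agree near $\partial B_2$. So $g$ is invariant, psh and $2\lambda$-Lipschitz on $\C^N$, and it equals $f$ on $B_1$. Let $\rho\propto e^{-g}$.

\begin{lem}\label{l:global}
We have $\rho(B_1)\ge1/2$ and $C_P(\rho)\le19$.
\end{lem}

\begin{proof}
Fix $\theta\in S$, and let $m(r)=r^{2N-1}e^{-g(r\theta)}$. For $r\ge1$ we have $m'\le-2Nm$, so $\int_1^\infty m\le m(1)/(2N)$. Since $g$ is nondecreasing along rays, $\int_0^1m\ge m(1)/(2N)$. This proves the first claim.

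If $y$ is bounded and Lipschitz with $y(1)=0$, then
\[
2N\int_1^\infty y^2m\le-\int_1^\infty y^2m'=2\int_1^\infty yy'm .
\]
By Cauchy--Schwarz,
\begin{equation}\label{e:hardy}
\int_1^\infty y^2m\le\int_1^\infty(y')^2m .
\end{equation}

Proposition~\ref{p:flat} for $g+|z|^2/4$, together with Holley--Stroock, shows that $\rho$ restricted to $B_2$ has Poincar\'e constant at most $2e$. Let $u$ be bounded and Lipschitz, with mean zero on $B_2$. Let $\chi=\min\{1,(|z|-1)_+\}$. Applying \eqref{e:hardy} to $\chi u$ on each ray,
\[
\int u^2d\rho\le\int_{B_2}u^2d\rho+\int(\chi u)^2d\rho\le3\int_{B_2}u^2d\rho+2\int|\nabla u|^2d\rho\le(6e+2)\int|\nabla u|^2d\rho.\qedhere
\]
\end{proof}

\subsection{The walk}

Put $\delta=1/(2\lambda)$. From $x$, the Metropolis ball walk proposes $x+\delta w$, with $w$ uniform in $B_1$. It accepts with probability $\min\{1,e^{g(x)-g(x+\delta w)}\}$, which is at least $1/e$.

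\begin{lem}\label{l:walk}
This walk has spectral gap $\Omega(1/(N\lambda^2))$.
\end{lem}

\begin{proof}
For bounded measurable $u$, let $Q(x)=\E_w\big(u(x+\delta w)-u(x)\big)^2$. The Dirichlet form of the walk is at least $\E_\rho Q/(2e)$.

Let $\kappa(w)=(N+1)(1-|w|^2)$. Direct integration gives $\E\kappa=1$, $\E\kappa^2\le2$ and $\E(\partial_\xi\kappa)^2=2(N+1)$ for each real unit vector $\xi$. Define $\tilde u(x)=\E_w[\kappa(w)u(x+\delta w)]$. Since $\kappa$ vanishes on $\partial B_1$, the function $\tilde u$ is Lipschitz, with
\[
\nabla\tilde u(x)=-\delta^{-1}\E_w\big[\nabla\kappa(w)\big(u(x+\delta w)-u(x)\big)\big].
\]
Cauchy--Schwarz gives $|u-\tilde u|^2\le2Q$ and $|\nabla\tilde u|^2\le2(N+1)\delta^{-2}Q$. By Lemma~\ref{l:global},
\[
\Var_\rho(u)\le2\,\E_\rho|u-\tilde u|^2+38\,\E_\rho|\nabla\tilde u|^2\le\big(4+76(N+1)\delta^{-2}\big)\E_\rho Q. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:oracle}]
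The uniform law on $B_1$ has density at most $2e^L$ relative to $\rho$. Started from it, the lazy walk is within $\epsilon$ of $\rho$ after $O(N\lambda^2(L+\log(1/\epsilon)))$ steps. Reject outputs outside $B_1$. Since $\rho(B_1)\ge1/2$, this proves (1).

For (2), let $Z(t)=\int_{B_1}e^{-tf}$ and $k=\lceil L\rceil+1$. Then $Z(0)$ is known. Each ratio $Z((j+1)/k)/Z(j/k)$ is the mean of $e^{-f/k}\in[1/e,1]$ under a law that we can sample by (1). Estimate each ratio to relative error $O(\epsilon/k)$ and multiply.

Now let $\|z\|_K=\inf\{t>0:z/t\in K\}$ be the gauge of $K$. Since $K$ is balanced and pseudoconvex, $\log\|z\|_K$ is psh \cite{JP}, and hence so is $\|z\|_K$. Star-shapedness about $B_r$ gives $\|x+y\|_K\le\|x\|_K+|y|/r$. So the theorem applies to
\[
f=4N(\|z\|_K-1)_+,\qquad L=4N/r .
\]
This $f$ vanishes on $K$. Integrating along rays gives $\int_{\C^N}e^{-f}\le2\vol K$. So a sample lands in $K$ with probability at least $1/2$, and is then uniform on $K$. Multiplying this probability by $\int_{B_1}e^{-f}$ gives $\vol K$. Bisection with the membership oracle evaluates $f$ to exponentially small error, which changes the law of a polynomially long run by an exponentially small amount.
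\end{proof}

\subsection{Returning to the sphere}

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
Take $\beta=1$ as before. Regard $f=\sum_i|F_i|^2$ as a polynomial on $\C^N$. It is invariant and psh. By Cauchy's estimate it is $2\cdot6^p\|f\|_\infty$-Lipschitz on $B_2$. So Theorem~\ref{t:oracle} samples $\rho_0\propto e^{-f}\one_{B_1}$.

Draw $z\sim\rho_0$, and output $z/|z|$ with probability $e^{f(z)-f(z/|z|)}\le1$. Otherwise repeat. An accepted output has law exactly $\mu$. The acceptance probability is
\[
\frac{\int_{\partial B_1}e^{-f}}{2N\int_{B_1}e^{-f}}=\frac{N-p\,\E_{\rho_0}f}{N},
\]
by the divergence theorem for the vector field $ze^{-f}$.

We claim that $\E_{\rho_0}f_i\le1$ for each $i$. Apply Theorem~\ref{t:hor}(a) on $B_1$ with $\psi=f_i+\eta|z|^2$, $\varphi=f-f_i$ and $v=\bar F_i$. By \eqref{e:mean}, $v$ is orthogonal to all holomorphic functions. Also $|\bar\partial v|_A\le1$. Letting $\eta\to0$ proves the claim.

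So the acceptance probability is at least $\nu/N\ge1/N$. It suffices to run $O(N\log(1/\epsilon))$ trials, each with a correspondingly smaller sampling error.
\end{proof}

\section{Hardness: proof of Theorem~\ref{t:hard}}\label{s:hard}

We encode a hard problem in a few variables $x$ and add many variables $y$. The equations on $y$ slightly exceed the threshold. Although they have many nonzero solutions, entropy then forces $y$ to be small. Constants below depend only on $p$.

\subsection{Encoding a formula}

Take an instance of positive 1-in-3 SAT, which is NP-complete \cite{GJ}. Pad it to have variables $1,\dots,m-1$ and at most $m$ clauses, with $m$ large. For $x=(x_0,\dots,x_{m-1})\in\C^m$, let $P(x)$ consist of the forms
\[
x_j^{p-1}(x_j-x_0)\ \text{ for each variable }j,\qquad(x_i+x_j+x_k-x_0)^p\ \text{ for each clause }\{i,j,k\}.
\]
A satisfying assignment gives a unit vector at which $P$ vanishes.

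Conversely, suppose $|x|=1$ and $|P(x)|\le\delta^p$, where $\delta=1/(6\sqrt m)$. Then for each $j\ge1$ there is $a_j\in\{0,1\}$ with $|x_j-a_jx_0|\le\delta$. Hence $1\le\sqrt m(|x_0|+\delta)$, and so $|x_0|\ge5\delta$. Each clause has $|a_i+a_j+a_k-1|\,|x_0|\le4\delta$. Therefore $(a_j)$ is a satisfying assignment. Call such an $x$ \emph{good}.

\subsection{Padding}

Put
\[
M=p\lceil m^{2/\gamma}\rceil,\qquad n_1=M/p+2m,\qquad N=M+m .
\]
Let $G$ consist of $n_1$ independent Kostlan forms in $y\in\C^M$, and let $F(x,y)=(P(x),G(y))$. Then $pn\le M+4pm\le N+N^\gamma$. Markov's inequality for the sum of the squared coefficients of $G$ gives $\|f\|_\infty\le2N^{p+2}$ with probability $1-o(1)$.

Let $Z_G(b)$ be the mean of $e^{-b|G|^2}$ over the unit sphere of $\C^M$, and define $Z_P(b)$ likewise on $\C^m$. Both are nonincreasing in $b$. We have
\begin{equation}\label{e:first}
\E Z_G(b)=(1+b)^{-n_1}.
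\end{equation}
For independent uniform unit vectors $y,y'$, the variable $t=|\langle y,y'\rangle|^2$ has density $(M-1)(1-t)^{M-2}$. Therefore
\[
\frac{\E Z_G(b)^2}{(\E Z_G(b))^2}=\E_t\Big(1-\frac{b^2t^p}{(1+b)^2}\Big)^{-n_1}\le\E_t(1-t)^{-n_1}=\frac{M-1}{M-1-n_1}\le3 .
\]
The last step uses $p\ge2$ and that $m$ is large. By the Paley--Zygmund inequality, with probability at least $1/12$,
\begin{equation}\label{e:pz}
Z_G(n_1)\ge\tfrac12(1+n_1)^{-n_1}\ge\tfrac1{2e}\,n_1^{-n_1}.
\end{equation}

\subsection{Comparing weights}

Assume the formula is satisfiable. Write $z=(\sqrt{1-r}\,\hat x,\sqrt r\,\hat y)$ with $\hat x,\hat y$ unit vectors. Under $\mu_\beta$, the variable $r$ has unnormalized density
\[
r^{M-1}(1-r)^{m-1}\,Z_P\big(\beta(1-r)^p\big)\,Z_G(\beta r^p).
\]
We measure all weights on this scale, with $\beta=N^{p+3}$.

\emph{Total weight.} The map $P$ is $O(\sqrt m)$-Lipschitz on the unit ball and has a zero on the sphere. A cap of radius $t\le1$ has measure at least $(t/3)^{2m}$. Hence $Z_P(\beta)\ge e^{-1}(Cm\beta)^{-m}$. Integrate over $r\le(n_1/\beta)^{1/p}$, which is at most $1/2$, and use \eqref{e:pz}. The total weight is at least
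\[
\mathcal W=\frac{1}{2e^2M}\,\beta^{-M/p}\,(2Cm\,n_1^2\,\beta)^{-m}.
\]

\emph{Large $r$.} By \eqref{e:first}, the expected weight of $\{r\ge1/2\}$ is at most
\[
\int_{1/2}^1r^{M-1}(\beta r^p)^{-n_1}dr\le4^{pm}\beta^{-M/p-2m}.
\]
With probability at least $23/24$, the weight is at most $24$ times this bound. Its ratio to $\mathcal W$ is then at most $O(M)\,(C'N^3/\beta)^m=o(1)$.

\emph{Small $r$ and $\hat x$ not good.} The weight of this event, with $r\le1/2$, is at most
\[
\exp(-\beta2^{-p}\delta^{2p})\le\exp(-72^{-p}N^3).
\]
This is $o(\mathcal W)$, because $\mathcal W\ge\exp(-O(N\log N))$.

So with probability at least $1/24-o(1)$ over $G$, the system meets the stated bounds, and a sample from $\mu_\beta$ has $r\le1/2$ and good $\hat x$ with probability $1-o(1)$. Rounding the coefficients to polynomially many bits changes $\beta f$ by $o(1)$. Decoding also tolerates exponentially small errors in the sample. A sampler with error $1/2$ therefore finds a satisfying assignment with constant probability, and the assignment can be checked. Hence $\mathrm{NP}=\mathrm{RP}$. \qed

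\begin{proof}[Remark on the real case]\renewcommand{\qedsymbol}{}
Over $\R$ with $p=2$, replace $G$ by the single form $\sum_jy_j^2$. The total weight is still at least $\exp(-O(N\log N))$, and $\{r\ge1/2\}$ has weight at most $e^{-\beta/4}$. The same reduction then needs only $2m+1\le N^\gamma$ equations.
\end{proof}

\section{Conclusion}

For complex polynomial least squares, the worst-case complexity of sampling is decided by the sign of the first Chern class $N-pn$, up to lower-order terms. On the positive side, neither the temperature nor the singularities of the solution set affect the spectral gap bound.

Three questions remain open. For $1\le\nu<20pN^{2/3}$ we have a polynomial-time sampler, but no gap for Langevin diffusion on the sphere. We do not know the complexity when $pn-N$ is nonnegative and subpolynomial. Finally, our running times are polynomial in $\beta$, and it would be interesting to reduce this to a polynomial in $\log\beta$.

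\end{document}
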